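\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{teorm}{Theorem 1}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[teo]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{A rank bound for depth-four identities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study identities in which $k$ products, each of $s$ polynomials of degree at most $d$, add up to zero. We prove that if such an identity is simple and minimal, then its factors have transcendence degree at most $(310\,k^9d^7\log_2^2(ksd))^d$, over any field. For every fixed $d$, this is the bound polynomial in $k$ and $\log s$ that Beecken, Mittmann and Saxena conjectured in positive characteristic. The same method gives a Sylvester--Gallai theorem for hypersurfaces of bounded degree in arbitrary characteristic.
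\end{abstract}

\maketitle

\section{Introduction}

Rank bounds are a central tool in polynomial identity testing. They assert that a short sum of products can vanish only if its factors depend on few quantities. Let $K$ be a field and consider an identity
\begin{equation}\label{eq-identity}
T_1+\dots+T_k=0,\qquad T_a=q_{a1}\cdots q_{as},
\end{equation}
where the $q_{aj}\in K[x_1,\dots,x_n]$ are non-zero and have degree at most $d$. It is \emph{simple} if $\gcd(T_1,\dots,T_k)=1$, and \emph{minimal} if no non-empty proper subsum vanishes. Its \emph{rank} is the transcendence degree of the $q_{aj}$ over $K$.

The case $d=1$ is well understood. Dvir and Shpilka \cite{DS} gave the first bound. Kayal and Saraf \cite{KSaraf} removed the dependence on $s$ over the reals, and Saxena and Seshadhri \cite{SS} obtained the bound $O(k^2\log s)$ over every field. The logarithm is unavoidable in positive characteristic (Example \ref{ex-additive}).

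For arbitrary $d$, the problem was posed in 2011 by Beecken, Mittmann and Saxena. They conjectured that the rank of a simple and minimal identity is bounded by a polynomial in $dk$ in characteristic zero, and by a polynomial in $dk\log s$ in positive characteristic \cite[Conj.~28]{BMS}. Following a programme of Gupta \cite{Gupta}, bounds independent of $s$ were found by Peleg and Shpilka for $k=3$, $d=2$ \cite{PS}, by Garg, Oliveira and Sengupta for $k=3$ and all $d$ \cite{GOS}, and by Garg, Oliveira, Sengupta, Shalmon and Shpilka for $d=2$ and all $k$ \cite{GOSSS}. These results concern characteristic zero. The quasi-polynomial identity test of \cite{DDS} covers all constant $k$ and $d$, but does not bound the rank. In positive characteristic, we know of no published bound that improves substantially on the trivial one, $ks$, for any $d\geq2$.

Two obstacles appear in that case. Derivatives no longer detect algebraic independence or multiplicities. Moreover, intersecting $k$ factors in order to eliminate terms produces varieties of degree up to $d^k$, which is too large for a bound polynomial in $k$. Our main result avoids both.

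\begin{teorm}
Over any field, a simple and minimal identity \eqref{eq-identity} has rank at most
\[
\bigl(310\,k^9d^7\log_2^2(ksd)\bigr)^d .
\]
\end{teorm}

Thus the conjecture holds in positive characteristic for every fixed $d$, with a polynomial that does not depend on the field. We do not prove the whole conjecture: our exponent grows with $d$, and in characteristic zero we do not remove the factor $\log s$.

One step of our argument resembles the proof of Chow's theorem for Levi-flat hypersurfaces by Fern\'andez-P\'erez, Mol and Rosas \cite[Prop.~3.1]{FMR}. They sort plane curves of bounded degree by their orders along finitely many branches. Two curves with equal orders span a pencil in which some member has higher order, and B\'ezout's Theorem limits the total order available. A similar step occurs here for a valuation of maximal rank (Proposition \ref{prop-valuation}), which we combine with a halving argument (Proposition \ref{prop-collisions}). It shows that, among many independent hypersurfaces, there is one on which coprime polynomials mostly stay coprime.

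Other ingredients also have antecedents. Logarithmic bounds by halving are familiar from two-query locally decodable codes \cite{GKST,DS}, and Proposition \ref{prop-valuation} plays the role of the monomials of small support in \cite{Forbes}. Terms are eliminated by successive restrictions, as in \cite{KSaxena,KSaraf,SS}. We restrict only to linear spaces, found by the classical dimension count, so that degrees never grow.

The article is organized as follows. Section \ref{sec-flats} collects elementary facts on families of linear spaces. Section \ref{sec-rank} contains the two propositions just mentioned and the proof of Theorem 1. In Section \ref{sec-ordinary} we apply the method to the Sylvester--Gallai problem for hypersurfaces.

\section{Families of flats}\label{sec-flats}

From now on $K$ is algebraically closed, and $\F$ is a finite set of pairwise non-proportional irreducible polynomials in $K[x_1,\dots,x_n]$, of degree at most $d$. Let $F\supset K$ be an algebraically closed field, and let $\alpha,\beta\in F^n$ have $2n$ coordinates algebraically independent over $K$. Thus $\ell(\tau)=\alpha+\tau\beta$ is a generic line. We fix an integer $N$ and put $B=\binom{N+d}{d}$.

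A \emph{family of width $w$}, where $1\leq w\leq N$, is an irreducible closed set $Z\subset(F^n)^w$ that is stable under the action of $\GL_w(F)$ on tuples $\Xi=(\xi_1,\dots,\xi_w)$. Being closed, $Z$ is stable under all $w\times w$ matrices. Hence its projection $Y(Z)\subset F^n$ to the first factor is an irreducible closed cone, which contains the span $\langle\Xi\rangle$ of each $\Xi\in Z$. From $Z\subset Y(Z)^w$ we get
\begin{equation}\label{eq-cone}
\codim Y(Z)\leq \frac{\codim Z}{w}.
\end{equation}

A family $Z'$ of width $w-c$ is a \emph{refinement of $Z$ of cost $c$} if each member of $Z'$ consists of the last $w-c$ entries of a member of $Z$, and $\codim Z'\leq\codim Z+cB$. In that case $Y(Z')\subset Y(Z)$. Costs add up under successive refinements.

\begin{lem}\label{lem-cylinder}
Let $Z$ have width $w>u\geq0$. Let $(\xi_1,\dots,\xi_w)\in Z$, $p\in F^n$ and $b_1,\dots,b_u\in\F$. There is a refinement $Z'$ of cost $u$ such that, for all $\Xi'\in Z'$, we have $(\xi_1,\dots,\xi_u,\Xi')\in Z$ and the polynomials
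\[
b_j\Bigl(p+\sum_{i\leq u}z_i\xi_i+\sum_i\sigma_i\xi'_i\Bigr),\qquad 1\leq j\leq u,
\]
do not involve the variables $\sigma_i$.
\end{lem}

\begin{proof}
The set of $\Xi'$ with $(\xi_1,\dots,\xi_u,\Xi')\in Z$ is a section of $Z$ by an affine subspace. Its components therefore have codimension at most $\codim Z$ in $(F^n)^{w-u}$. It contains $0$. The condition on the $b_j$ amounts to at most $uB$ further equations, all satisfied at $0$. The resulting set is stable under the connected group $\GL_{w-u}(F)$, and so are its components. By Krull's theorem, a component through $0$ has codimension at most $\codim Z+uB$.
\end{proof}

We measure how much $f\in\F$ varies along a family. Write
\[
f(\ell(\tau)+\sigma\xi)=\sum_e f_e(\tau,\xi)\,\sigma^e .
\]
Let $e(f)$ be the largest $e$ such that $f_e$ is not identically zero on $F\times Y(Z)$. We call $f$ \emph{active} if $e(f)>0$. In that case, let $z(f)$ be the number of $\tau\in F$ such that $f_{e(f)}(\tau,\cdot)$ vanishes on $Y(Z)$, so that $z(f)\leq d-1$. The \emph{weight} of an active $f$ is
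\[
\wt_Z(f)=d\,e(f)-z(f)\in\{1,\dots,d^2\},
\]
and the weight of an inactive $f$ is $0$. Under refinement, either $e(f)$ decreases, or it is unchanged and $z(f)$ does not decrease. So weights never increase.

\begin{lem}\label{lem-end}
If no member of $\F$ is active, then $\trdeg_K\F\leq\codim Y(Z)$.
\end{lem}

\begin{proof}
The set $\alpha+Y(Z)$ lies in the fibre through $\alpha$ of the map with coordinates $f\in\F$. As $\alpha$ is generic over $K$, this fibre has pure dimension $n-\trdeg_K\F$.
\end{proof}

\begin{lem}\label{lem-base}
Given $Z$, there are $\tau_0\in K$ and $\xi\in Y(Z)$ with the following property. If $p_0=\ell(\tau_0)$, then the polynomials $f(p_0+\sigma\xi)\in F[\sigma]$, for $f$ active, have degree $e(f)$ and are pairwise coprime.
\end{lem}

\begin{proof}
Choose $\xi\in Y(Z)$ such that $f_{e(f)}(\cdot,\xi)\neq0$ for all active $f$. The total degree of $f(\ell(\tau)+\sigma\xi)\in F[\tau,\sigma]$ is attained by a power of $\tau$. Hence its non-constant factors stay non-constant when $\sigma=0$. The polynomials $f(\ell(\tau))$ are pairwise coprime, because $\ell$ is generic. So the polynomials $f(\ell(\tau)+\sigma\xi)$ are pairwise coprime too. It suffices to choose $\tau_0$ outside the zeros of their leading coefficients and resultants with respect to $\sigma$.
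\end{proof}

For the rest of this section, fix $Z$ and such a point $p_0$. Activity and the numbers $e(f)$ will refer to this $Z$. The coordinates of $p_0$ are algebraically independent over $K$, so no non-zero polynomial over $K$ vanishes at $p_0$. For active $f$, put $h_f=f_{e(f)}(\tau_0,\cdot)$. We say that $f$ \emph{drops} on a refinement $Z'$ if $h_f$ vanishes on $Y(Z')$. In that case
\begin{equation}\label{eq-drop}
\wt_{Z'}(f)<\wt_Z(f).
\end{equation}

A \emph{position} is a pair $(p,Z')$, with $p\in F^n$ and $Z'$ a refinement of $Z$, such that each flat $p+\langle\Xi'\rangle$, $\Xi'\in Z'$, is contained in a flat $p_0+\langle\Xi\rangle$, $\Xi\in Z$. We call the $p+\langle\Xi'\rangle$ the \emph{flats of the position}. On a flat $p_0+\langle\Xi\rangle$, an inactive polynomial is constant, and an active $f$ has degree at most $e(f)$, with homogeneous part $h_f$ in that degree. Translations do not change this part. Consequently, at any position:
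\begin{itemize}
\item an inactive $f$ takes the non-zero value $f(p_0)$ on all the flats;
\item an active $f$ has degree at most $e(f)$ on all the flats, and its homogeneous part of degree $e(f)$ is $h_f$.
\end{itemize}

We call $f$ \emph{null} at a position if it vanishes on all its flats. Let $\U$ be a set of active polynomials. We call $f\in\U$ \emph{isolated in $\U$} at $(p,Z')$ if there is $\xi\in Y(Z')$ such that $h_f(\xi)\neq0$ and $f(p+\sigma\xi)$ is coprime to $f'(p+\sigma\xi)$ for every non-null $f'\in\U\setminus\{f\}$. Such a $\xi$ is a \emph{witness} for $f$. Witnesses form an open subset of $Y(Z')$, defined by the non-vanishing of $h_f$ and of resultants. An isolated polynomial is not null. By Lemma \ref{lem-base}, at the position $(p_0,Z)$ every member of $\U$ is isolated.

\section{The rank bound}\label{sec-rank}

We begin with the valuation. Write $z=(z_1,\dots,z_t)$.

\begin{prop}\label{prop-valuation}
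Let $b_1,\dots,b_t\in F[z]$ be algebraically independent over $F$. There are a valuation $v$ of $F(z)$, trivial on $F$ and with value group $\Gamma$, homomorphisms $\lambda_1,\dots,\lambda_t\colon\Gamma\to\mathbb Z$, and irreducible factors $\pi_1,\dots,\pi_t$ of $b_1\cdots b_t$, not necessarily distinct, such that:
\begin{enumerate}
\item $\lambda_j(v(h))\geq0$ and $\sum_j\lambda_j(v(h))\leq\deg h$ for every non-zero $h\in F[z]$;
\item $\lambda_j(v(\pi_j))\geq1$ for every $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a monomial valuation of $F(b_1,\dots,b_t)$ in which the $b_j$ have $\mathbb Z$-independent values. Extend it to a valuation $v_0$ of the finite extension $E=F(z)$. Its residue field is algebraic over $F$, hence equal to $F$. Let $(O,\mathfrak m)$ be its valuation ring.

Let $\eta=(\eta_1,\dots,\eta_t)$ be new variables and let $\Omega$ be an algebraic closure of $E(\eta)$. Factor
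\begin{equation}\label{eq-roots}
b_j(z+\tau\eta)=b_j(z)\prod_{i\in I_j}(1-y_i\tau),\qquad y_i\in\Omega .
\end{equation}
The algebra $E[y]$ generated by all the $y_i$ contains the $b_j(z+\eta)$, which are algebraically independent over $E$. So it has dimension $t$. Each $y_i/\eta_1$ is algebraic over $E(\eta_2/\eta_1,\dots,\eta_t/\eta_1)$. Hence $E[y]$ is graded by the degree in $\eta_1$ over the algebraic closure of that field, with $\deg y_i=1$.

The graded pieces of $R=O[y]$ are finitely generated torsion-free $O$-modules, hence free. So $R/\mathfrak mR$ has the same Hilbert function as $E[y]$, and it has dimension $t$. Choose a prime $\mathfrak p\supset\mathfrak mR$ with $\dim R/\mathfrak p=t$, and a valuation $\tilde v$ of $\Omega$ whose ring dominates $R_{\mathfrak p}$. Then $\tilde v$ extends $v_0$, and $\tilde v(y_i)\geq0$ for all $i$. Moreover, $t$ of the residues $\bar y_i$ are algebraically independent over $F$. Call them $\bar y_1,\dots,\bar y_t$; they are distinct and non-zero.

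Extend $\tilde v$ to $\Omega(\tau)$ by the Gauss valuation, and define
\[
v(h)=\tilde v\bigl(h(z+\tau\eta)\bigr),\qquad h\in F(z)^* .
\]
By \eqref{eq-roots}, $v(b_j)=v_0(b_j)$. These values are independent, so $v$ also has residue field $F$. Divide $h(z+\tau\eta)$ by an element of $\Omega$ of the same value and reduce. This gives a non-zero rational function $\bar h(\tau)$ over the residue field of $\Omega$, well defined up to a scalar.

Suppose that $v(h)=v(h')$. As the residue field of $v$ is $F$, some member $h-ch'$ of their pencil, with $c\in F^*$, has strictly larger value. Therefore $\bar h$ and $\bar h'$ are proportional. It follows that
\[
\lambda_j(v(h))=\operatorname{ord}_{\tau=1/\bar y_j}\bar h
\]
is a well defined homomorphism on $\Gamma$. If $h$ is a polynomial, then $\bar h$ is a polynomial of degree at most $\deg h$, and counting its zeros gives (1). By \eqref{eq-roots}, the reduction of $b_1\cdots b_t$ vanishes at $1/\bar y_j$. So does the reduction of one of its irreducible factors, which gives (2).
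\end{proof}

Consider now a list $g_1,\dots,g_\mu\in F[z][\sigma]$ of non-constant polynomials, monic in $\sigma$, whose total degrees equal their degrees in $\sigma$ and are at most $d$. Suppose that these degrees add up to at most $M$. Let $\B_j$ be the set of indices $i$ such that $g_i$ is coprime to all the other members of the list over $F(z)$, but is not coprime to all of them over the function field of $\{\pi_j=0\}$.

\begin{prop}\label{prop-collisions}
With $\pi_1,\dots,\pi_t$ as in Proposition \ref{prop-valuation}, every such list satisfies
\[
\sum_{j=1}^t|\B_j|\leq 4d^4\mu\log_2M .
\]
\end{prop}

\begin{proof}
Extend $v$ to an algebraic closure of $F(z)$, and extend the $\lambda_j$ linearly to $\Gamma\otimes\mathbb Q$. Put $\supp\gamma=\{j:\lambda_j(\gamma)\neq0\}$. Let $\Y$ be the set of roots of the $g_i$, so that $|\Y|\leq\min(M,d\mu)$.

Let $y\neq y'$ be roots of $g_i$ and $g_{i'}$, where $i=i'$ is allowed. The monic polynomial whose roots are all the differences of a root of $g_i$ and a root of $g_{i'}$ has coefficients in $F[z]$ of degree at most $d^2$. When it is evaluated at $y-y'$, two of its non-zero terms have the same value. Hence $v(y-y')$ is a rational multiple of $v(c)-v(c')$ for two non-zero coefficients $c,c'$. By Proposition \ref{prop-valuation}(1),
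\begin{equation}\label{eq-support}
|\supp v(y-y')|\leq2d^2 .
\end{equation}

Write $D(y,\gamma)=\{y''\in\Y:v(y''-y)>\gamma\}$. Call $\gamma$ \emph{light for $y$} if there is $y'\neq y$ in $\Y$ with $v(y-y')=\gamma$ and $|D(y,\gamma)|\leq|D(y',\gamma)|$. The sets $D(y,\gamma)$ and $D(y',\gamma)$ are disjoint, and both lie in $D(y,\gamma')$ for all $\gamma'<\gamma$. So the size of $D(y,\cdot)$ at least doubles on passing each light value, and at most $\log_2M$ values are light for $y$.

Say that $y$ is \emph{$j$-marked} if $j\in\supp\gamma$ for some $\gamma$ that is light for $y$. If $n_j$ is the number of $j$-marked roots, then \eqref{eq-support} gives
\[
\sum_jn_j\leq d\mu\cdot2d^2\log_2M .
\]

Let $g,g'\in F[z][\sigma]$ be coprime monic factors of members of the list. We claim that if they have a common root modulo $\pi_j$, then one of them has a $j$-marked root. Indeed, $\pi_j$ divides $\Res(g,g')\neq0$, so $\lambda_j(v(\Res(g,g')))\geq1$ by Proposition \ref{prop-valuation}. The resultant is a product of differences of roots. Hence $j\in\supp v(y-y')$ for a root $y$ of $g$ and a root $y'$ of $g'$, and $v(y-y')$ is light for $y$ or for $y'$.

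The $g_i$ with $i\in\B_j$ are pairwise coprime, so at most $n_j$ of them have a $j$-marked root. By the claim, the remaining ones are pairwise coprime modulo $\pi_j$. Each of them shares a root modulo $\pi_j$ with an irreducible monic factor $g'$ of another member of the list, and by the claim $g'$ has a $j$-marked root. There are at most $n_j$ such factors $g'$, each with at most $d$ roots modulo $\pi_j$. Thus $|\B_j|\leq(d+1)n_j\leq2dn_j$, and the proposition follows.
\end{proof}

We return to the setting of Section \ref{sec-flats}, with $Z$ and $p_0$ fixed. Let $k\geq3$, and let $M\geq\max(2,d)$ be a bound for the sum of the degrees of the members of $\F$. Put
\[
L=\log_2M,\qquad \varepsilon=\frac1{8dk^2},\qquad t=\lceil16k^3d^4L\rceil .
\]
The next lemma moves a position into one of the hypersurfaces.

\begin{lem}\label{lem-step}
Let $(p,Z_1)$ be a position, where $Z_1$ has width greater than $t$. Let $\U_1\supset\dots\supset\U_r$ be non-empty sets of active polynomials, with $r\leq k$. Let $\G$ be a set of more than $\varepsilon|\U_1|$ polynomials isolated in $\U_1$. Then $Z_1$ has a refinement $Z_2$, of cost at most $t$, for which one of the following holds.
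\begin{enumerate}
\item[(a)] For some $l$, more than $\varepsilon|\U_l|$ members of $\U_l$ drop on $Z_2$.
\item[(b)] There are $b\in\G$ and a position $(p',Z_2)$, whose flats lie in flats of $(p,Z_1)$, such that:
\begin{itemize}
\item $b$ is null at the new position;
\item the members of $\U_1\setminus\{b\}$ that were not null at the old position do not vanish at $p'$;
\item for each $l$, the number of members of $\U_l$ that are not isolated in $\U_l$ increases by at most $|\U_l|/(2k^2)$.
\end{itemize}
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\leq t$ be maximal such that, for some $b_1,\dots,b_u\in\G$ and some $\Xi\in Z_1$, the polynomials $b_j(p+z_1\xi_1+\dots+z_u\xi_u)$ are algebraically independent. This condition on $\Xi$ is open, by the semicontinuity of fibre dimension. Since $Z_1$ is irreducible, we may assume that $\xi_1$ is a witness for every isolated member of every $\U_l$. Let $Z_2$ be the refinement given by Lemma \ref{lem-cylinder}.

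Suppose first that $u<t$. Let $\xi\in Y(Z_2)$ and $f\in\G$, and restrict to the points $p+\sum_{i\leq u}z_i\xi_i+\sigma\xi$. The $b_j$ are independent and do not involve $\sigma$. By the maximality of $u$, the polynomial $f$ is algebraic over them, so it does not involve $\sigma$ either. Hence $h_f(\xi)=0$. Every member of $\G$ drops on $Z_2$, and (a) holds.

Suppose now that $u=t$ and that (a) fails. Choose $\xi\in Y(Z_2)$ such that $h_f(\xi)\neq0$ for all $f\in\U_1$ that do not drop on $Z_2$. Let $\U_l^\circ$ be the set of such $f$ in $\U_l$, so that $|\U_l\setminus\U_l^\circ|\leq\varepsilon|\U_l|$. No member of $\U_l^\circ$ is null. Write $p(z)=p+\sum_{i\leq t}z_i\xi_i$. For $f\in\U_l^\circ$, the polynomial
\[
g_f(z,\sigma)=f(p(z)+\sigma\xi)/h_f(\xi)
\]
is monic in $\sigma$, and both its total degree and its degree in $\sigma$ equal $e(f)$.

If $f\in\U_l^\circ$ is isolated in $\U_l$, then $g_f$ is coprime to the other $g_{f'}$, $f'\in\U_l^\circ$. Indeed, $h_f(\xi_1)\neq0$, so the total degree of $g_f$ is attained by a power of $z_1$. A common factor would therefore remain non-constant on the line $p+z_1\xi_1$, which is impossible because $\xi_1$ is a witness.

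Apply Proposition \ref{prop-valuation} to the $b_j(p(z))$, and Proposition \ref{prop-collisions} to each list $(g_f)_{f\in\U_l^\circ}$. We obtain sets $\B_j^{\,l}$ with
\[
\sum_{j=1}^t\sum_{l=1}^r\frac{|\B_j^{\,l}|}{|\U_l|}\leq4kd^4L\leq\frac t{4k^2}.
\]
So we can fix $j$ such that $|\B_j^{\,l}|\leq|\U_l|/(4k^2)$ for all $l$. The polynomial $\pi_j$ divides $b(p(z))$ for some $b\in\{b_1,\dots,b_t\}$. Let $p'=p(z^0)$, where $z^0$ is a general point of $\{\pi_j=0\}$.

By Lemma \ref{lem-cylinder}, $(p',Z_2)$ is a position, its flats lie in flats of $(p,Z_1)$, and $b$ is null there. Since $\xi_1$ is a witness for $b$, the factor $\pi_j$ is non-constant on the line $p+z_1\xi_1$. It therefore divides no $f'(p(z))$ with $f'\in\U_1\setminus\{b\}$ non-null at the old position. These $f'$ do not vanish at $p'$.

It remains to count. Consider the members of $\U_l$ that were isolated, and discard those outside $\U_l^\circ$ and those in $\B_j^{\,l}$. On the line $p'+\sigma\xi$, each remaining one is coprime to all the other members of $\U_l^\circ$. The members of $\U_l\setminus\U_l^\circ$ that are not null at the new position are non-zero at $p'$. Together they have at most $d\varepsilon|\U_l|$ roots on this line, and each root belongs to at most one remaining polynomial. We discard those polynomials too. What is left is isolated at the new position, with witness $\xi$. The number discarded is at most
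\[
\Bigl((d+1)\varepsilon+\frac1{4k^2}\Bigr)|\U_l|\leq\frac{|\U_l|}{2k^2}.
\]
Thus (b) holds.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof {\rm (of Theorem 1)}]
Simplicity, minimality and rank do not change under algebraic extensions, so we may assume that $K$ is algebraically closed. If $k\leq2$, all factors are constant; so let $k\geq3$. Let $\F$ be the set of irreducible factors of the terms, and write
\[
T_a=c_a\prod_{f\in\F}f^{m_a(f)},\qquad c_a\in K^* .
\]
It suffices to bound $\trdeg_K\F$. We take $M=ksd$ and
\[
X=k^9d^7L^2,\qquad N=\lceil308X\rceil .
\]
Given a family $Z$ and $a,a'\in\{1,\dots,k\}$, let $\A_{aa'}$ be the set of active $f$ with $m_a(f)\neq m_{a'}(f)$. By simplicity, every active $f$ lies in one of these sets.

\medskip
\noindent\emph{Claim. If $Z$ has width greater than $kt$ and some $f$ is active, then there are a refinement $Z'$ of cost at most $kt$ and a pair $a,a'$ such that more than $\varepsilon|\A_{aa'}|/k$ members of $\A_{aa'}$ have smaller weight for $Z'$ than for $Z$.}
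\medskip

Choose $p_0$ by Lemma \ref{lem-base}. For $\nu\geq1$, let $\U(\nu)$ be the union of the sets $\A_{aa'}$ that have at most $\nu$ elements. Consider the graph on $\{1,\dots,k\}$ whose edges are these pairs $a,a'$. The set $\U(\nu)$ consists of the active $f$ for which $a\mapsto m_a(f)$ is non-constant on some connected component. Hence the $\U(\nu)$ form a chain with at most $k-1$ distinct non-empty members. Taking a spanning forest, we see that $\U(\nu)$ is a union of at most $k$ of the sets $\A_{aa'}$. In particular $|\U(\nu)|\leq k\nu$.

For $S\subset\{1,\dots,k\}$, let $G_S=\gcd(T_a:a\in S)$ and $\A(S)=\bigcup_{a,a'\in S}\A_{aa'}$. If $\A(S)\neq\emptyset$, put
\[
\U_S=\U\bigl(\max_{a,a'\in S}|\A_{aa'}|\bigr).
\]
Then $\A(S)\subset\U_S$ and $|\U_S|\leq k|\A(S)|$. Also, $\U_S$ can only shrink when $S$ does.

We construct successive positions and non-empty sets $S$. After $i$ steps, the family will be a refinement of $Z$ of cost at most $it$, and the following will hold:
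\begin{enumerate}
\item $|S|\leq k-i$, and $\sum_{a\in S}T_a/G_S$ vanishes on the flats of the position;
\item no member of $\A(S)$ is null;
\item if $\A(S)\neq\emptyset$, then in each member $\U\subset\U_S$ of the chain, at most $i|\U|/(2k^2)$ polynomials are not isolated.
\end{enumerate}
For $i=0$, take the position $(p_0,Z)$ and $S=\{1,\dots,k\}$.

Suppose that $\A(S)\neq\emptyset$. Let $\G$ consist of the members of $\A(S)$ that are isolated in $\U_S$. Since $i<k$,
\[
|\G|\geq\Bigl(\frac1k-\frac1{2k}\Bigr)|\U_S|>\varepsilon|\U_S| .
\]
Apply Lemma \ref{lem-step} to $\G$ and to the non-empty members of the chain contained in $\U_S$. In case (a), more than $\varepsilon|\U|$ members of some $\U$ drop. As $\U$ is a union of at most $k$ sets $\A_{aa'}$, one of those contains more than $\varepsilon|\U|/k\geq\varepsilon|\A_{aa'}|/k$ members that drop. By \eqref{eq-drop}, the Claim holds.

In case (b), let $S'$ be the set of $a\in S$ at which $m_a(b)$ is smallest. It is a proper subset of $S$, because $b\in\A(S)$. For $a\in S\setminus S'$, the polynomial $T_a/G_S$ is divisible by $b$, so it vanishes on the new flats. Hence
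\[
\frac{G_{S'}}{G_S}\sum_{a\in S'}\frac{T_a}{G_{S'}}
\]
vanishes on them as well. The irreducible factors of $G_{S'}/G_S$ are inactive or belong to $\A(S)\setminus\{b\}$. None of them vanishes at $p'$, which lies on every new flat. This gives (1) for $S'$. Properties (2) and (3) follow from (b), since $b\notin\A(S')$.

If case (a) never occurs, then after at least one and at most $k-1$ steps we reach a proper subset $S$ with $\A(S)=\emptyset$. All the factors of the $T_a/G_S$, $a\in S$, are then inactive. They take the same values on the flats of the position as at $p_0$. By (1), the sum $\sum_{a\in S}T_a/G_S$ vanishes at $p_0$, so it is the zero polynomial. This contradicts minimality and proves the Claim.

\medskip
Start with $Z=(F^n)^N$, and apply the Claim repeatedly while there are active polynomials. Consider the integers
\[
\Phi_{aa'}=\sum_{f\in\A_{aa'}}\wt_Z(f)\leq d^2|\A_{aa'}|\leq M^3 .
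\]
None of them increases. Each application multiplies a non-zero one by at most
\[
1-\frac{\varepsilon}{kd^2}=1-\frac1{8k^3d^3}.
\]
A given pair is therefore used at most $1+8k^3d^3\ln M^3\leq18k^3d^3L$ times, and there are at most $9k^5d^3L$ applications in all. Since $t\leq17k^3d^4L$, their total cost, even with one further application, is at most
\[
(9k^5d^3L+1)\,kt\leq154X\leq N/2 .
\]
So the width is always sufficient, and the process ends with a family $Z$ for which no polynomial is active. This family has width at least $N/2$ and codimension at most $BN/2$. By Lemma \ref{lem-end} and \eqref{eq-cone},
\[
\trdeg_K\F\leq B=\binom{N+d}{d}\leq(N+1)^d\leq(310X)^d . \qedhere
\]
\end{proof}

In characteristic zero, Pereira and Yuzvinsky \cite{PY} proved that a pencil of hypersurfaces with irreducible general member and three members that are unions of hyperplanes is a linear pull-back from $\mathbb P^4$. Theorem 1 gives a constraint of this kind for all degrees and characteristics.

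\begin{cor}
Consider a pencil of hypersurfaces of degree $D$ in $\mathbb P^n_K$, without fixed components. Suppose that three distinct members have all their irreducible components of degree at most $d$. Then the intersection of all these components has dimension at least $n-(310\cdot3^9d^7\log_2^2(3Dd))^d$.
\end{cor}

\begin{proof}
The three equations satisfy a simple and minimal identity with $k=3$ and $s\leq D$. The equations of the components define a map on $K^{n+1}$ that sends $0$ to $0$. Its fibre over $0$ has codimension at most their transcendence degree.
\end{proof}

The following examples show that neither $s$ nor $d$ can be removed from the bound.

\begin{example}\label{ex-additive}
(Compare \cite{KSaxena,SS}.) In characteristic $p>0$, let $V$ be the $\mathbb F_p$-span of $x_1,\dots,x_\rho$, and let $P(y)=\prod_{v\in V}(y+v)$. This polynomial is additive in $y$. Thus $P(y)+P(y')-P(y+y')=0$ is a simple and minimal identity with $k=3$, $d=1$ and $s=p^\rho$. Its rank is $\log_ps+2$.
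\end{example}

\begin{example}
Over any field, take $T_1=x_1\cdots x_d$ and $T_2=y_1\cdots y_d$ as products of variables, and $T_3=-T_1-T_2$ as a single factor of degree $d$. The identity is simple and minimal, with $k=3$, $s=d$ and rank $2d$.
\end{example}

\section{Ordinary points}\label{sec-ordinary}

Sylvester--Gallai theorems assert that an arrangement of large rank has a point lying on few of its members. For hypersurfaces of bounded degree in characteristic zero, such theorems were conjectured by Gupta \cite{Gupta}; see \cite{GOS,GOSSS} for results and references. The identity entered the proof of Theorem 1 only through the choice of the sets $\U$ and the final contradiction. We close with a statement in which there is no identity.

\begin{teo}
Let $f_1,\dots,f_m$ be pairwise non-proportional irreducible polynomials of degree at most $d$ over an algebraically closed field $K$. Let $q\geq1$ and $k=\max(q,3)$. If
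\[
\trdeg_K(f_1,\dots,f_m)>\bigl(310\,k^9d^7\log_2^2(kmd)\bigr)^d ,
\]
then some point of $K^n$ lies on exactly $q$ of the hypersurfaces $\{f_i=0\}$.
\end{teo}

\begin{proof}
Suppose that there is no such point. The condition is constructible over $K$, so there is none in $F^n$ either. Take $\F=\{f_1,\dots,f_m\}$ and $M=kmd$, with $L,\varepsilon,t,N$ as in Section \ref{sec-rank}.

Let $Z$ be a family of width greater than $kt$ whose set $\U$ of active polynomials is non-empty. Starting from $(p_0,Z)$, apply Lemma \ref{lem-step} repeatedly to the single set $\U$, taking for $\G$ all its isolated members. Before each of the first $q$ steps, $|\G|\geq(1-q/(2k^2))|\U|>\varepsilon|\U|$.

In case (b), one more polynomial becomes null. The other non-null members of $\U$, and all inactive polynomials, are non-zero at the new point. If (b) occurred $q$ times, that point would lie on exactly $q$ hypersurfaces. So (a) occurs, and we obtain a refinement of cost at most $kt$ on which more than $\varepsilon|\U|$ polynomials drop. It multiplies $\sum_f\wt_Z(f)$ by at most $1-\varepsilon/d^2$.

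Starting from $(F^n)^N$, we reach a family with no active polynomials after at most $18k^3d^3L$ such refinements. Their total cost is at most $N/2$. Lemma \ref{lem-end} and \eqref{eq-cone} now give $\trdeg_K\F\leq(N+1)^d$, which contradicts the hypothesis.
\end{proof}

\end{document}
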